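\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,thm-restate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Reaching the Integrality Gap for Multiway Cut\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Multiway cut asks for a cheapest set of edges whose removal disconnects $k$ given terminals of an undirected graph from each other. Under the Unique Games Conjecture, it is NP-hard to beat the integrality gap $\tau^*$ of the CKR relaxation, which lies between $1.2325$ and $1.2787$. The known algorithms with a ratio bounded away from $2$ solve this relaxation, which has $k$ variables per node. We give a $(\tau^*+\eps)$-approximation that runs in near-linear time, for every constant $\eps>0$ and any number of terminals. We also solve the relaxation itself within a factor $1+\eps$ in time $m\cdot\mathrm{poly}(\log n,1/\eps)$.

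Both results come from a dimension reduction for the simplex. However large $k$ is, merging the terminals at random into $K$ groups retains, in expectation, a $1-O(\sqrt{(\log K)/K})$ fraction of the LP optimum and a $1-O(1/\log K)$ fraction of the integral optimum. The first loss is tight up to the factor $\sqrt{\log K}$, and the second is tight up to a constant. The main ingredient is a list decoder that is almost non-expansive in total variation distance.
\end{abstract}

\section{Introduction}

An instance of the multiway cut problem consists of an undirected graph $G=(V,E)$ with $n$ nodes and $m$ edges, weights $w:E\to\R_+$, and terminals $t_1,\dots,t_k$. A multiway cut is a set of edges whose removal leaves no two terminals connected, and we seek one of minimum weight. We speak of \emph{$k$-way cut} when $k$ is fixed. Dahlhaus, Johnson, Papadimitriou, Seymour and Yannakakis \cite{DJPSY94} proved APX-hardness for $k\ge3$ and obtained the ratio $2-2/k$ from minimum isolating cuts.

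The better ratios known for large $k$ come from the relaxation of C\u{a}linescu, Karloff and Rabani \cite{CKR00}. Let $\Delta_k:=\{x\in\R^k_+:\sum_i x_i=1\}$ be the simplex, with vertices $e^1,\dots,e^k$, and let $d(x,y):=\frac12\|x-y\|_1$. The CKR relaxation is
\[
\min\Big\{\sum_{uv\in E}w(uv)\,d(x^u,x^v)\ :\ x^v\in\Delta_k\ \ \forall v\in V,\quad x^{t_i}=e^i\ \ \forall i\in[k]\Big\}.
\]
Let $\tau_k^*$ be its worst integrality gap on $k$ terminals, and let $\tau^*:=\sup_k\tau_k^*$.

A sequence of rounding schemes \cite{CKR00,KKSTY04,BNS13,SV14} led to the bound $\tau^*\le1.2787$ of Brakensiek, Huang, Potechin and Zwick \cite{BHPZ26a}. The lower bound rose from $8/7$ \cite{FK00} to $1.2$ \cite{AMM17}, and then to $1.20016$ in the work of B\'erczi, Chandrasekaran, Kir\'aly and Madan \cite{BCKM20}, who moved from the two-dimensional simplex to the three-dimensional one. Recently, Brakensiek et al.\ \cite{BHPZ26b} proved $\tau^*\ge1.22232$, and Chakarov and Makarychev \cite{ChM26} proved $\tau^*\ge1.2325$. By a theorem of Manokaran, Naor, Raghavendra and Schwartz \cite{MNRS08}, every constant ratio below $\tau^*$ is NP-hard to achieve under the Unique Games Conjecture (UGC). A proof of the conjecture has been announced \cite{OAI26}.

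These improvements have not reached fast algorithms. All isolating cuts can be found at the cost of $O(\log k)$ maximum flows \cite{LP20,AKT21}, so the ratio $2$ is available in time $m^{1+o(1)}$ \cite{CKLPPS22}. The CKR relaxation, in contrast, has $nk$ variables, and $k$ may be linear in $n$. Chekuri and Madan \cite{CM16} noted the lack of fast algorithms for the convex relaxation of which it is the graph case. To our knowledge, no constant ratio below $2$ was known in almost-linear time for unbounded $k$.

We do not narrow the interval for $\tau^*$. We show that, whatever its value is, near-linear time suffices to approach it.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$, there is a randomized algorithm for multiway cut, with any number of terminals, that runs in time $O(m\log^{O(1)}n)$ and returns a $(\tau^*+\eps)$-approximate solution with high probability. The exponent of the logarithm does not depend on $\eps$.
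\end{theorem}

In particular, the ratio $1.279$ is achievable in near-linear time. Under UGC, polynomial time offers no better approximation threshold than near-linear time, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. Our second result concerns the relaxation itself, and its dependence on $1/\eps$ is polynomial.

\begin{theorem}\label{thm:lp}
Suppose that the weights are polynomially bounded integers. For every $\eps\in(0,1)$, a randomized algorithm running in time $m\cdot\mathrm{poly}(\log n,1/\eps)$ finds, with high probability, a feasible solution of the CKR relaxation whose cost is within a factor $1+\eps$ of the optimum. Every node of this solution has $O(1/\eps)$ non-zero coordinates.
\end{theorem}

Both theorems rest on a structural fact, Theorem \ref{thm:merge}: randomly merging the terminals into a constant number of groups has little effect on either the fractional or the integral optimum.

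\section{Background and Result}

We write $\OPT$ and $\LP$ for the integral and fractional optima. For a map $x:V\to\R^k$, let $\cost(x):=\sum_{uv\in E}w(uv)\,d(x^u,x^v)$. For a labeling $P$ of the nodes, $\delta(P)$ is the set of edges whose ends have different labels, and $\cost(P):=w(\delta(P))$. For a node set $S$, $\delta(S)$ is the set of edges leaving $S$.

A \emph{coloring} is a map $c:[k]\to[K]$. It defines a $K$-way cut instance in which the terminals of each color are merged; an unused color becomes an isolated terminal. The two optima of this instance are
\begin{align*}
\OPT_c&:=\min\{\cost(P)\ :\ P:V\to[K],\ P(t_i)=c(i)\ \forall i\in[k]\},\\
\LP_c&:=\min\{\cost(x)\ :\ x:V\to\Delta_K,\ x^{t_i}=e^{c(i)}\ \forall i\in[k]\}.
\end{align*}
Merging coordinates does not increase $d$. Hence $\LP_c\le\LP$, and likewise $\OPT_c\le\OPT$. We prove an approximate converse, with bounds that depend on neither the graph nor $k$.

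\begin{theorem}\label{thm:merge}
For every instance and a uniformly random coloring $c:[k]\to[K]$,
\[
\E\,\LP_c\ge\Big(1-O\Big(\sqrt{\tfrac{\log K}{K}}\Big)\Big)\LP
\qquad\text{and}\qquad
\E\,\OPT_c\ge\Big(1-O\Big(\tfrac1{\log K}\Big)\Big)\OPT .
\]
\end{theorem}

The lower bounds of \cite{AMM17,BCKM20,BHPZ26b,ChM26} build instances with many terminals out of a simplex of fixed dimension. Theorem \ref{thm:merge} goes in the other direction, and it applies to every instance. It also has an algorithmic form, which uses no complexity assumption.

\begin{corollary}\label{cor:blackbox}
For every $\eps\in(0,1)$ there is $K=2^{O(1/\eps)}$ with the following property. One call to any $\gamma$-approximation algorithm for $K$-way cut, on a graph with at most $m$ edges, and near-linear additional time yield a multiway cut of expected weight at most $(1+\eps)\gamma\,\OPT$.
\end{corollary}

\paragraph{Conventions.}
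The notation $\tilde O$ hides a fixed power of $\log n$, where $n$ always refers to the input graph. Real arithmetic, exponentials, logarithms and sampling from $[0,1]$ have unit cost.

We assume that the weights are polynomially bounded positive integers. For Theorem \ref{thm:main} and Corollary \ref{cor:blackbox}, this costs a factor $1+\eps$. Indeed, let $w^*$ be the largest number such that the edges of weight at least $w^*$ connect two terminals. Then $w^*\le\OPT\le mw^*$, so we may contract the edges heavier than $mw^*$ and round the other weights up to multiples of $\eps w^*/m$. The proof of Theorem \ref{thm:merge} does not use this assumption.

We discard isolated nodes and components without terminals. Instances of value $0$ are recognized from their connected components, and all others have $\LP\ge1$. Our algorithms always return feasible solutions, which cost at most $w(E)=n^{O(1)}$. Guarantees in expectation and with high probability are therefore interchangeable up to a factor $1+\eps$: run the algorithm $O(\eps^{-1}\log n)$ times and keep the cheapest output.

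\section{Outline of Ideas}

Under a random coloring, a fixed multiway cut loses a $1/K$ fraction of its weight in expectation. This does not prove Theorem \ref{thm:merge}, because the merged instance is optimized after the colors are known. Its solution can seek out terminals of equal color and connect them. Section \ref{sec:limits} shows that this makes a real difference.

We instead consider a whole family of colorings at once, with one solution for each. A node then receives one point of $\Delta_K$ per coloring, and we call this sequence its \emph{profile}. The profiles of the terminals are the codewords of a code with large distance. The profile of any other node is an arbitrary received word. We will decode every profile into a point of $\Delta_k$, so that codewords go to vertices and distances grow by a factor of at most $1+\eps$. Decoding each node separately then gives a solution of the original relaxation.

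The natural $i$-th coordinate is the \emph{score} of terminal $i$, namely the agreement between the profile and the $i$-th codeword. There are two obstacles.
\begin{itemize}
\item A small change in the profile can change many small scores. We remove these by subtracting a threshold. The mass left over goes to an extra label, as in the non-opposite cuts of \cite{AMM17}. Only a short list of terminals survives.
\item Two profiles may differ only on the rare colorings in which several listed terminals have the same color. The difference is then counted several times. We therefore let a terminal of high score \emph{mask} the colorings in which it collides with another terminal. The mask is switched on gradually, and its strength is defined by a fixed point. The feedback from changing the mask then fits into the room that the mask creates.
\end{itemize}

For Theorem \ref{thm:lp}, the lists must be found without scanning all $k$ terminals at every node. We take the colorings from a Reed--Solomon code and apply the list decoder of Guruswami and Sudan \cite{GS99}. For integral solutions, the decoder is used only in the analysis. It shows that the terminals which remain connected after any $K$-way cut are cheap to separate.

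Reducing many classes to few by a code is the idea of error-correcting output codes in learning \cite{DB95}. The isolating cuts lemma \cite{LP20,AKT21} also splits the terminals according to a binary code. Our contribution is a decoder that loses only a factor $1+\eps$ on every pair of profiles, however close they are.

\section{From many terminals to few}\label{sec:reduction}

Let $\cC$ be a finite family of colorings $c:[k]\to[K]$, with repetitions allowed. Expectations are over a uniformly random $c\in\cC$. The \emph{collision probability} of $\cC$ is $\max_{i\ne j}\Pr(c(i)=c(j))$. A \emph{profile} $y$ assigns a point $y(c)\in\Delta_K$ to every $c\in\cC$. The \emph{$i$-th codeword} is the profile $c\mapsto e^{c(i)}$. For an integer $\ell\ge8$, define the distance, the scores and the list by
\[
D(y,y'):=\E\,d(y(c),y'(c)),\qquad s_i(y):=\E\,y_{c(i)}(c),\qquad L(y):=\{i\in[k]:s_i(y)\ge2/\ell\}.
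\]

We use three ingredients. The first is the decoder, which we construct in Section \ref{sec:decoder}.

\begin{restatable}{lemma}{lemDecode}\label{lem:decode}
Let $\ell\ge8$ be an integer, and let $\cC$ have collision probability at most $\rho:=1/(4\ell^2\ln(\ell+1))$. Then $|L(y)|<\ell$ for every profile $y$, and there is a map $\Phi$ from profiles to $\Delta_k$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\Phi$ maps the $i$-th codeword to $e^i$.
\item $d(\Phi(y),\Phi(y'))\le\frac{\ell}{\ell-4}D(y,y')$ for all profiles $y,y'$.
\item $s_i(y)\le\Phi_i(y)+4/\ell$ for all $y$ and $i$.
\item Given $y$, the list $L(y)$, the colors of its members, and an integer $r\ge1$, one can compute in time $\mathrm{poly}(|\cC|,\ell,r)$ a point of $\Delta_k$ that has at most $\ell$ non-zero coordinates and is within distance $2^{-r}$ of $\Phi(y)$.
\end{enumerate}
\end{restatable}

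The other two ingredients concern instances with few terminals. We prove them in Section \ref{sec:few}.

\begin{restatable}{lemma}{lemSolve}\label{lem:solve}
Given a coloring $c:[k]\to[K]$ and $\eps\in(0,1)$, a feasible fractional solution of cost at most $(1+\eps)\LP_c$ can be found with high probability in time $\tilde O(m)\cdot\mathrm{poly}(K,1/\eps)$.
\end{restatable}

\begin{restatable}{lemma}{lemRound}\label{lem:round}
For every $K\ge3$ and $\eps>0$, there is a random labeling $P:\Delta_K\to[K]$ with $P(e^a)=a$ for all $a$, and with $\Pr(P(x)\ne P(y))\le(\tau_K^*+\eps)\,d(x,y)$ for all $x,y$. It can be sampled, and evaluated at a given point, in time depending only on $K$ and $\eps$.
\end{restatable}

\subsection{Proof of Theorem \ref{thm:merge}}

We first bound the cost of completing a $K$-way cut to a multiway cut. The cuts in the next proposition may depend on the coloring in any way.

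\begin{prop}\label{prop:repair}
Let $\ell$ and $\cC$ be as in Lemma \ref{lem:decode}. For each $c\in\cC$, let $P_c:V\to[K]$ satisfy $P_c(t_i)=c(i)$ for all $i$. Let $R_c$ be the minimum weight of a multiway cut for $t_1,\dots,t_k$ in $G-\delta(P_c)$. Then
\[
\E\,R_c\le\frac{4}{\ln(1+\ell/4)}\,\E\,\cost(P_c).
\]
\end{prop}

\begin{proof}
Give each node $v$ the profile $y^v(c):=e^{P_c(v)}$, and let $x^v:=\Phi(y^v)$. By Lemma \ref{lem:decode}, we have $x^{t_i}=e^i$ and $\cost(x)\le2\,\E\,\cost(P_c)$. Moreover,
\begin{equation}\label{eq:score}
\Pr(P_c(v)=c(i))=s_i(y^v)\le x_i^v+4/\ell .
\end{equation}
Let $\Lambda:=\ln(1+\ell/4)$. Independently of $c$, draw $\theta\in(0,1)$ with density $1/(\Lambda(\theta+4/\ell))$, and put
\[
S_i:=\{v\in V:P_c(v)=c(i),\ x_i^v>\theta\}.
\]
The only terminal in $S_i$ is $t_i$. Hence $R_c\le\sum_i w(\delta(S_i)\setminus\delta(P_c))$.

Consider an edge $uv$ with $x_i^v\le x_i^u$. If it lies in $\delta(S_i)\setminus\delta(P_c)$, then $x_i^v\le\theta<x_i^u$ and $P_c(v)=c(i)$. For each such $\theta$, the last event has probability at most $\theta+4/\ell$ by \eqref{eq:score}. So the edge lies in this set with probability at most $|x_i^u-x_i^v|/\Lambda$. Summing over $i$ and over the edges gives $\E\,R_c\le2\,\cost(x)/\Lambda$.
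\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:merge}]
We may assume that $K$ is large. Let $\cC$ consist of all colorings, so that its collision probability is $1/K$. Let $\ell$ be the largest integer with $4\ell^2\ln(\ell+1)\le K$. Then $\ell=\Theta(\sqrt{K/\log K})$.

For each $c$, fix an optimal solution $(y^v(c))_{v\in V}$ for $\LP_c$. The profile $y^{t_i}$ is the $i$-th codeword. By Lemma \ref{lem:decode}, the map $v\mapsto\Phi(y^v)$ is a feasible solution of cost at most $\frac{\ell}{\ell-4}\E\,\LP_c$. Thus $\E\,\LP_c\ge(1-4/\ell)\LP$.

Next, let $P_c$ attain $\OPT_c$. Then $\OPT\le\OPT_c+R_c$ for every $c$. Proposition \ref{prop:repair} now gives $\OPT\le(1+O(1/\log K))\,\E\,\OPT_c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lp}}

In the following result, the points need not have distinct first coordinates.

\begin{theorem}[Guruswami and Sudan \cite{GS99}]\label{thm:gs}
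Given $Y\subseteq\F_q^2$ and an integer $1\le h<q$, one can list in time $\mathrm{poly}(q)$ all polynomials over $\F_q$ of degree at most $h$ whose graph contains more than $\sqrt{h|Y|}$ points of $Y$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:lp}]
Let $\ell:=\lceil24/\eps\rceil$ and $h:=\lceil\log_2k\rceil$. Choose a prime $q$ with $4h\ell^3<q\le8h\ell^3$. Let $p_i$ be the polynomial over $\F_q$, of degree less than $h$, whose coefficients are the binary digits of $i-1$. The family $\cC$ consists of the $q$ colorings $c_\xi(i):=p_i(\xi)$ for $\xi\in\F_q$. It uses $K=q$ colors, and its collision probability is at most $h/q<1/(4\ell^3)\le\rho$.

Apply Lemma \ref{lem:solve} to each coloring with accuracy $\eps/4$. This gives a profile $y^v$ for every node. Since $\LP_c\le\LP$,
\[
\sum_{uv\in E}w(uv)\,D(y^u,y^v)\le(1+\eps/4)\LP .
\]

To find $L(y^v)$, let $Y:=\{(\xi,a):y^v_a(c_\xi)\ge1/\ell\}$. Then $|Y|\le\ell q$. If the graph of $p_i$ contains $N$ points of $Y$, then $s_i(y^v)\le N/q+1/\ell$. So every $i\in L(y^v)$ has $N\ge q/\ell>\sqrt{h\ell q}$, and Theorem \ref{thm:gs} lists $p_i$. We read off the indices from the coefficients of the listed polynomials and compute their scores. This determines $L(y^v)$ in time $\mathrm{poly}(q)$.

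Put $x^{t_i}:=e^i$. For every other node, let $x^v$ be the approximation to $\Phi(y^v)$ from Lemma \ref{lem:decode}(iv), with $r:=\lceil\log_2(8w(E)/\eps)\rceil$. Since $\ell/(\ell-4)\le1+\eps/5$ and $\LP\ge1$,
\[
\cost(x)\le(1+\eps/5)(1+\eps/4)\LP+2\cdot2^{-r}w(E)\le(1+\eps)\LP .
\]
Each node has at most $\ell$ non-zero coordinates. The running time is as claimed because $q=O(\eps^{-3}\log n)$.
\end{proof}

\subsection{Proofs of Corollary \ref{cor:blackbox} and Theorem \ref{thm:main}}

\begin{proof}[Proof of Corollary \ref{cor:blackbox}]
Choose $\ell=2^{O(1/\eps)}$ with $16/\ln(1+\ell/4)\le\eps$, and let $K:=\lceil4\ell^2\ln(\ell+1)\rceil$. The algorithm has three steps.
\begin{enumerate}
\item Color the terminals independently and uniformly with $K$ colors.
\item Run the given algorithm on the merged instance. Let $P_c$ be its output, and delete $\delta(P_c)$.
\item In the remaining graph, with the original terminals, use Theorem \ref{thm:lp} to find a fractional solution $x$ of expected cost at most twice the optimum. Draw $\theta$ uniformly from $(0,1)$, and delete $\delta(\{v:x_i^v>\theta\})$ for every $i$.
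\end{enumerate}
The deleted edges form a multiway cut. Step 3 takes time $\tilde O(m)$, since every node of $x$ has $O(1)$ non-zero coordinates. Given $P_c$, its expected cost is at most $2\,\E\,\cost(x)\le4R_c$.

Fix the internal random choices of the algorithm in Step 2, so that $P_c$ is a function of $c$. Apply Proposition \ref{prop:repair}, and then average over these choices. The total expected weight is at most $(1+\eps)\,\E\,\cost(P_c)\le(1+\eps)\gamma\,\OPT$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For constant $K$ and $\eps$, solve the relaxation of a $K$-way cut instance by Lemma \ref{lem:solve}, and round it by Lemma \ref{lem:round}. This takes time $\tilde O(m)$ and has expected ratio at most $(1+\eps)(\tau_K^*+\eps)$. Use this algorithm in Corollary \ref{cor:blackbox}. Since $\tau_K^*\le\tau^*\le2$, the resulting ratio is $\tau^*+O(\eps)$. Rescaling $\eps$ and repeating the algorithm completes the proof.
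\end{proof}

\section{An almost non-expansive decoder}\label{sec:decoder}

We restate the lemma to be proved in this section.

\lemDecode*

The bound on the list is the usual Johnson-type count. Suppose that $I\subseteq L(y)$ has $\ell$ elements, and let $n_a(c)$ of them have color $a$ under $c$. Since $n_a\le1+\binom{n_a}2$, we get the contradiction
\[
2\le\sum_{i\in I}s_i(y)=\E\sum_a y_a(c)\,n_a(c)\le1+\E\sum_a\binom{n_a(c)}2\le1+\rho\binom\ell2<2 .
\]

\subsection{Construction}

A \emph{mask} is a vector $b\in[0,1]^k$ with $\|b\|_1\le\ell$. For a mask $b$, define
\[
\psi_i(c,b):=\prod_{j\ne i:\ c(j)=c(i)}(1-b_j),\qquad
z_i(y,b):=1-\E\big[(1-y_{c(i)}(c))\,\psi_i(c,b)\big].
\]
Thus $z_i$ is the score of $i$ when masked colorings count as full agreement. We have $z_i(y,0)=s_i(y)$. The variable $b_j$ occurs in $\psi_i$ only when $j\neq i$ and $c(j)=c(i)$. Hence
\begin{equation}\label{eq:M}
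0\le M_{ij}:=\frac{\partial z_i}{\partial b_j}\le\rho,
\qquad\text{and so}\qquad
s_i(y)\le z_i(y,b)\le s_i(y)+\rho\ell\le s_i(y)+1/\ell .
\end{equation}

Let $\beta$ be the continuous non-decreasing function
\[
\beta(u):=\begin{cases}
0&\text{if }u\le3/\ell,\\
\big((\ell+1)^{\ell u-3}-1\big)/\ell&\text{if }3/\ell<u<4/\ell,\\
1&\text{if }u\ge4/\ell .
\end{cases}
\]
On the middle interval, the choice of $\rho$ gives
\begin{equation}\label{eq:beta}
\beta'(u)=\frac{\beta(u)+1/\ell}{4\rho\ell}\le\frac1{2\rho\ell}.
\end{equation}

\begin{claim}\label{cl:fixed}
For every profile $y$, there is a unique mask $b=b(y)$ with $b_i=\beta(z_i(y,b))$ for all $i$. It is supported on $L(y)$ and is a Lipschitz function of $y$.
\end{claim}

\begin{proof}
Let $T_y(b)_i:=\beta(z_i(y,b))$. If $i\notin L(y)$, then $z_i<3/\ell$ by \eqref{eq:M}. So $T_y(b)$ is supported on $L(y)$, and in particular it is a mask. By \eqref{eq:M} and \eqref{eq:beta},
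\[
\|T_y(b)-T_y(b')\|_1\le|L(y)|\cdot\frac1{2\rho\ell}\cdot\rho\|b-b'\|_1\le\frac12\|b-b'\|_1 .
\]
Thus $T_y$ has a unique fixed point. The same inequality gives $\|b(y)-b(y')\|_1\le2\|T_y(b(y'))-T_{y'}(b(y'))\|_1$, and $T_y(b)$ is Lipschitz in $y$, uniformly in $b$.
\end{proof}

From now on, $z_i$ and $\psi_i$ are evaluated at $b=b(y)$. Define
\[
x_i:=\frac{\max\{z_i-4/\ell,\,0\}}{1-4/\ell}\quad(i\in[k]),\qquad x_0:=1-\sum_{i=1}^kx_i .
\]
Let $A:=\{i\in[k]:x_i>0\}$. Every $i\in A$ has $b_i=1$, so $A\subseteq L(y)$.

\begin{claim}\label{cl:simplex}
$x_0\ge0$.
\end{claim}

\begin{proof}
If $|A|\le1$, this follows from $z_i\le1$. Suppose that $|A|\ge2$. If two members of $A$ have the same color under $c$, then both have $\psi_i=0$. Therefore $\sum_{i\in A}y_{c(i)}(c)\psi_i\le1$ for every $c$. Also,
\[
z_i=\E[y_{c(i)}(c)\psi_i]+\E[1-\psi_i]\le\E[y_{c(i)}(c)\psi_i]+\rho\ell .
\]
As $\rho\ell\le1/\ell$, we obtain $\sum_{i\in A}(z_i-4/\ell)\le1-3|A|/\ell\le1-4/\ell$.
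\end{proof}

We merge the extra coordinate with the first one and set
\[
\Phi(y):=(x_0+x_1,x_2,\dots,x_k)\in\Delta_k .
\]

\subsection{Proof of Lemma \ref{lem:decode}}

\paragraph{Properties (i) and (iii).}
For the $i$-th codeword, we have $z_i=1$ and hence $x_i=1$. By Claim \ref{cl:simplex}, all other coordinates vanish. For every profile, \eqref{eq:M} gives $s_i\le z_i\le x_i+4/\ell\le\Phi_i+4/\ell$.

\paragraph{Property (ii).}
Move the profile along the segment $(1-t)y+ty'$ for $t\in[0,1]$. By Claim \ref{cl:fixed}, the vectors $b$, $z$ and $x=(x_0,\dots,x_k)$ are Lipschitz in $t$. Fix $t\in(0,1)$ at which they are all differentiable, and denote derivatives by dots. Merging coordinates does not increase distances, so it suffices to prove
\[
\tfrac12\|\dot x\|_1\le\frac{D(y,y')}{1-4/\ell}.
\]

If $i\in[k]\setminus A$, then $x_i$ is at its minimum, so $\dot x_i=0$. The entries of $\dot x$ sum to zero. Hence the positive entries and the negative entries each have total absolute value $\frac12\|\dot x\|_1$, and one of these two sets avoids the index $0$. It therefore suffices to show that
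\begin{equation}\label{eq:goal}
\Big|\sum_{i\in S}\dot z_i\Big|\le D(y,y')\qquad\text{for every }S\subseteq A .
\end{equation}

Let $\gamma_j:=\beta'(z_j)$ if $0<b_j<1$, and let $\gamma_j:=0$ otherwise. Then $\dot b_j=\gamma_j\dot z_j$ in both cases, since in the second case $b_j$ is at an extreme value. By the chain rule,
\begin{equation}\label{eq:chain}
\dot z_i=\E\big[\dot y_{c(i)}(c)\,\psi_i\big]+\sum_jM_{ij}\gamma_j\dot z_j,
\qquad\text{where }\dot y=y'-y .
\end{equation}

We eliminate the last term by taking a suitable combination of these equations. Consider the linear system
\begin{equation}\label{eq:adjoint}
\lambda_j=\one[j\in S]+\gamma_j\sum_i\lambda_iM_{ij}\qquad(j\in[k]).
\end{equation}
Fewer than $\ell$ of the $\gamma_j$ are non-zero, so $\sum_j\gamma_j\le1/(2\rho)$ by \eqref{eq:beta}. By \eqref{eq:M}, the linear operator on the right of \eqref{eq:adjoint} is non-negative and has $\ell_1$-norm at most $1/2$. Summing its geometric series gives a solution $\lambda\ge0$ with $\|\lambda\|_1\le2|S|\le2\ell$. Substitute this bound into \eqref{eq:adjoint}, and use \eqref{eq:beta} and the fact that $b_j=1$ on $S$. We get
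\begin{equation}\label{eq:lambda}
\lambda_j=0\ \text{ if }b_j=0,\qquad
\lambda_j\le\tfrac12(b_j+1/\ell)\ \text{ if }0<b_j<1,\qquad
\lambda_j\le1\ \text{ if }b_j=1 .
\end{equation}
Multiplying \eqref{eq:chain} by $\lambda_i$, summing over $i$, and using \eqref{eq:adjoint} yields
\begin{equation}\label{eq:test}
\sum_{i\in S}\dot z_i=\E\sum_{a\in[K]}\dot y_a(c)\,g_a(c),
\qquad\text{where }g_a(c):=\sum_{i:\ c(i)=a}\lambda_i\psi_i(c,b).
\end{equation}

We claim that $0\le g_a(c)\le1$. Suppose first that some $i$ of color $a$ has $b_i=1$. Then $\psi_j=0$ for every other $j$ of color $a$, and so $g_a(c)=\lambda_i\psi_i\le1$. Otherwise, \eqref{eq:lambda} gives
\[
g_a(c)\le\frac12\sum_{i:\ c(i)=a}b_i\psi_i+\frac{|\{i:b_i>0\}|}{2\ell}\le\frac12+\frac12 .
\]
Here the sum is at most $1$ because it is the probability that exactly one of several independent events, with probabilities $b_i$, occurs.

Since $\sum_a\dot y_a(c)=0$ and $g_a(c)\in[0,1]$, we have $|\sum_a\dot y_a(c)g_a(c)|\le\frac12\|\dot y(c)\|_1$. Together with \eqref{eq:test}, this proves \eqref{eq:goal}.

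\paragraph{Property (iv).}
Start from the zero mask and apply $T_y$ a total of $r$ times. All iterates are supported on $L(y)$, so only the listed terminals enter the computation. The map $T_y$ is monotone by \eqref{eq:M}. Hence the resulting mask $\hat b$ satisfies $\hat b\le b(y)$ and $\|\hat b-b(y)\|_1\le\ell2^{-r}$.

Define $\hat x$ from $\hat b$ as $x$ was defined from $b(y)$. Then $0\le\hat x_i\le x_i$ for $i\in[k]$, and
\[
\sum_{i=1}^k(x_i-\hat x_i)\le\ell\cdot\frac{\rho\ell2^{-r}}{1-4/\ell}\le2^{-r}.
\]
So $(\hat x_0+\hat x_1,\hat x_2,\dots,\hat x_k)$ lies in $\Delta_k$, is supported on $L(y)\cup\{1\}$, and is within distance $2^{-r}$ of $\Phi(y)$. \qed

\section{Instances with few terminals}\label{sec:few}

In both proofs of this section, we work in the hyperplane $H:=\{x\in\R^K:\sum_ax_a=1\}$ and then return to the simplex. Write $u^+:=\max\{u,0\}$, and define $\pi:H\to\Delta_K$ by
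\[
\pi_a(x):=\min\Big\{1,\sum_{b\le a}x_b^+\Big\}-\min\Big\{1,\sum_{b<a}x_b^+\Big\}.
\]
This map is the identity on $\Delta_K$. Also, $\pi(x)=e^a$ if $x_a$ is the only positive coordinate of $x$.

\begin{claim}\label{cl:retract}
$d(\pi(x),\pi(y))\le d(x,y)$ for all $x,y\in H$.
\end{claim}

\begin{proof}
Let $j$ be the first index with $\sum_{b\le j}x_b^+\ge1$. Then $\pi$ keeps the positive coordinates before $j$ and merges all other coordinates into coordinate $j$. Thus $\pi$ is continuous and piecewise linear, and each linear piece merges coordinates. Subdivide the segment from $x$ to $y$ according to the pieces.
\end{proof}

\subsection{Proof of Lemma \ref{lem:solve}}

\lemSolve*

We follow the approach to approximate flows of Sherman \cite{She13,She17} and of Kelner, Lee, Orecchia and Sidford \cite{KLOS14}: precondition the problem, and run a first-order method on a smoothed objective. The preconditioner is provided by the following result.

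\begin{theorem}[Peng \cite{Peng16}, using R\"acke, Shah and T\"aubig \cite{RST14}]\label{thm:peng}
In a connected graph with polynomially bounded integer weights, each of the following can be computed in time $\tilde O(m)$ with high probability:
\begin{enumerate}[label=(\alph*)]
\item a $2$-approximate minimum cut between two given nodes;
\item a family $\cS$ of non-empty proper node sets, of total size $\tilde O(n)$, such that every demand vector $b$ with sum zero and $|b(S)|\le w(\delta(S))$ for all $S\in\cS$ can be routed with at most $\alpha w(e)$ flow on each edge $e$. Here $1\le\alpha=\tilde O(1)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:solve}]
We may assume that $\LP_c>0$ and that some node is not a terminal.

\emph{A starting solution.} For each used color $a$, find a $2$-approximate minimum cut $\delta(S_a)$, where $S_a$ contains the terminals of color $a$ and no others. Thresholding the coordinates of an optimal solution $x^*$ shows that the corresponding minimum cuts have total weight at most $2\LP_c$. Give each node the first color $a$ whose set contains it, or the color $K$ if there is none. This is a feasible solution $x^0$, and its cost $U$ satisfies $\LP_c\le U\le4\LP_c$.

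\emph{Preconditioning.} Contract all terminals to one node $t$, and compute $\cS$ in the resulting connected graph. For $S\in\cS$, let $\chi_S:=(\one_S-\one_S(t))/w(\delta(S))$. For a function $\phi$ on the nodes with $\phi(t)=0$, let $\|\phi\|_w:=\sum_{uv}w(uv)|\phi(u)-\phi(v)|$. We claim that
\begin{equation}\label{eq:hull}
\phi\in\alpha\|\phi\|_w\cdot\mathrm{conv}\{\pm\chi_S:S\in\cS\}.
\end{equation}
Otherwise, a separating hyperplane gives a vector $b$ with $|\langle b,\chi_S\rangle|\le1$ for all $S$ and $\langle b,\phi\rangle>\alpha\|\phi\|_w$. We may choose $b(t)$ so that $b$ sums to zero. Then $|b(S)|\le w(\delta(S))$ for all $S\in\cS$, so $b$ is routed by a flow $f$ with $|f|\le\alpha w$. But then $\langle b,\phi\rangle=\sum_{uv}f(uv)(\phi(u)-\phi(v))\le\alpha\|\phi\|_w$, a contradiction.

Write $x^*=x^0+\sum_{a<K}\phi_a\,(e^a-e^K)$. Each $\phi_a$ vanishes on the terminals, and $\sum_a\|\phi_a\|_w\le2\LP_c+2U\le4U$. By \eqref{eq:hull}, $x^*$ is a convex combination of the maps
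\[
x^0\pm4\alpha U\chi_S\,(e^a-e^K)\qquad(S\in\cS,\ a<K).
\]
Call them $X_1,\dots,X_N$. Each maps $V$ into $H$, is correct on the terminals, and costs at most $\Lambda:=5\alpha U$.

Let $C$ be the matrix with one row for each pair of an edge $uv$ and a color $a$, whose entry in column $j$ is the $a$-th coordinate of $\frac12w(uv)(X_j^u-X_j^v)$. For $p\in\Delta_N$, the map $\sum_jp_jX_j$ costs $\|Cp\|_1$. Hence $\min_p\|Cp\|_1\le\LP_c$, and every column of $C$ has $\ell_1$-norm at most $\Lambda$. A product with $C$ or $C^T$ takes time $\tilde O(Km)$: for each color, it needs one pass over the edges and one pass over the sets in $\cS$.

\emph{Iteration.} We use the Frank--Wolfe method \cite{FW56}. Let $\sigma:=\eps U/8$ and $\mu:=\sigma/\ln N$. For $\|f\|_\infty\le1$, let $p(f)\in\Delta_N$ be proportional to $(\exp(-(C^Tf)_j/\mu))_j$, and put
\[
\Psi(f):=-\mu\ln\sum_j\exp(-(C^Tf)_j/\mu).
\]
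Then $\nabla\Psi(f)=Cp(f)$, and
\[
\Psi(f)\le\min_j(C^Tf)_j\le\LP_c,\qquad\langle f,Cp(f)\rangle\le\Psi(f)+\mu\ln N\le\LP_c+\sigma .
\]

Start from $f=0$. In each step, let $g:=\mathrm{sign}(Cp(f))$. If $\langle g-f,Cp(f)\rangle\le\sigma$, stop. In that case $\|Cp(f)\|_1\le\LP_c+2\sigma\le(1+\eps)\LP_c$. Applying $\pi$ to $\sum_jp_j(f)X_j$ at every node gives the required solution, by Claim \ref{cl:retract}.

Otherwise, replace $f$ by $f+s(g-f)$, where $s:=\sigma\mu/(4\Lambda^2)\le1$. The second derivative of $\Psi$ in the direction $g-f$ is at least $-\|C^T(g-f)\|_\infty^2/\mu\ge-4\Lambda^2/\mu$. So $\Psi$ increases by at least
\[
s\sigma-\frac{2\Lambda^2s^2}{\mu}=\frac{\sigma^2\mu}{8\Lambda^2}.
\]
Since $\Psi(0)=-\sigma$ and $\Psi\le U$, the method stops after $O(\alpha^2\eps^{-3}\log N)$ steps.
\end{proof}

\subsection{Proof of Lemma \ref{lem:round}}

\lemRound*

Karger, Klein, Stein, Thorup and Young \cite{KKSTY04} showed by duality that some random labeling achieves the factor $\tau_K^*$. We need one with a finite description, so we run their duality argument over polyhedral labelings. We pass through sets of finite perimeter, which also appear in the lower bound of \cite{ChM26}.

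Identify $H$ with $\R^{K-1}$ by dropping the last coordinate, and let $\Omega:=(-1,2)^{K-1}$. A labeling $Q:\Omega\to[K]$ has \emph{finite perimeter} if each indicator $\one_{Q=a}$ has bounded variation. It is \emph{polyhedral} if it is constant on each cell of a finite hyperplane arrangement. For $v\in\cD:=\{e^a-e^b:a<b\}$, let
\[
\mu_{Q,v}:=\tfrac12\sum_a|\partial_v\one_{Q=a}| .
\]
For polyhedral $Q$, this is the area measure on the facets between different labels, weighted by $|\langle\nu,v\rangle|$, where $\nu$ is the unit normal. We use two known facts.
\begin{enumerate}[label=(F\arabic*)]
\item A sequence of labelings with uniformly bounded perimeter has a subsequence that converges in $L^1$ to a labeling of finite perimeter \cite[Theorem 3.23]{AFP00}.
\item Every labeling $Q$ of finite perimeter is the $L^1$-limit of polyhedral labelings $Q_j$ whose total interface areas converge to that of $Q$ \cite{BCG17}. By Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP00}, it follows that $\int W\,d\mu_{Q_j,v}\to\int W\,d\mu_{Q,v}$ for every $v$ and every bounded continuous $W$.
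\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:round}]
Choose $\eta>0$ with $(1+\eta)^2\tau_K^*<\tau':=\tau_K^*+\eps$. Let $o$ be the center of $\Delta_K$, and let $\zeta(x):=\pi(o+(1+\eta)(x-o))$. The map $\zeta:H\to\Delta_K$ is $(1+\eta)$-Lipschitz for $d$, and it equals $e^a$ near $e^a$. Take a small closed cube $Z$ centered at the origin such that $\zeta=e^a$ on $e^a+2Z$ for all $a$, and $\Delta_K+2Z\subset\Omega$. Let $s$ be the sum of two independent uniform points of $\frac12Z$. Its density $\kappa$ is continuous and supported on $Z$.

\emph{Labelings with a finite description.} A polyhedral $Q$ defines a random labeling of $\Delta_K$ as follows. Draw $s$. If $Q(e^a+s)=a$ for all $a$, use $x\mapsto Q(x+s)$. Otherwise, use the single-threshold rounding of \cite{CKR00}, which separates any $x,y$ with probability at most $2d(x,y)$. Define a continuous function on $\Delta_K\times\cD$ by
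\[
g_Q(x,v):=\int\kappa(z-x)\,d\mu_{Q,v}(z)+2\sum_a\Pr(Q(e^a+s)\ne a).
\]
Integrating the first term along a segment of direction $v$ gives the expected number of label changes of $Q$ on the shifted segment. Hence two points $x$ and $x+tv$ of $\Delta_K$ are separated with probability at most $\int_0^tg_Q(x+uv,v)\,du$.

Any two points $x,y\in\Delta_K$ are joined, inside $\Delta_K$, by segments parallel to $\cD$ of total length $d(x,y)$. So it suffices to find a finite convex combination of the functions $g_Q$ that is everywhere less than $\tau'$.

\emph{Duality.} Suppose that there is no such combination. Separate the convex hull of the $g_Q$ from the open convex set $\{g:\max g<\tau'\}$ of continuous functions. We obtain a probability measure $\omega$ on $\Delta_K\times\cD$ such that
\begin{equation}\label{eq:dual}
\int g_Q\,d\omega\ge\tau'\qquad\text{for every polyhedral }Q .
\end{equation}
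Let $W_v(z):=\eta'+\int\kappa(z-x)\,\omega(dx,\{v\})$, where $\eta'>0$ is chosen so that $\sum_v\int_\Omega W_v=1+\eta$.

For small $h$ with $1/h$ an integer, cut $\Omega$ into cubes of side $h$. Form a $K$-way cut instance whose nodes are the cubes. For $v\in\cD$, join each cube $B$ to $B+hv$, if that cube exists, by an edge of weight $h^{-1}\int_BW_v$. Merge the cubes with center in $e^a+2Z$ into terminal $a$. Applying $\zeta$ to the centers gives a fractional solution of cost at most $(1+\eta)^2$. By the definition of $\tau_K^*$, there is a labeling $Q_h$, constant on cubes and equal to $a$ on $e^a+Z$, such that
\[
\sum_{v\in\cD}\int_{\Omega\cap(\Omega-hv)}W_v(z)\,\frac{\one[Q_h(z+hv)\ne Q_h(z)]}{h}\,dz\le(1+\eta)^2\tau_K^* .
\]

The set $\cD$ contains the coordinate directions of $\R^{K-1}$, and $W_v\ge\eta'$. So the perimeters of the $Q_h$ are uniformly bounded. By (F1), a subsequence with $h\to0$ converges in $L^1$ to some $Q$ of finite perimeter, and $Q=a$ almost everywhere on $e^a+Z$. The difference quotients of $\one_{Q_h=a}$ in direction $v$ converge to $\partial_v\one_{Q=a}$ as distributions. Testing them against smooth compactly supported functions bounded in absolute value by $W_v$ gives
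\[
\sum_{v\in\cD}\int W_v\,d\mu_{Q,v}\le(1+\eta)^2\tau_K^* .
\]
Take polyhedral approximations $Q_j$ of $Q$ from (F2). Since $\kappa$ is bounded, $\Pr(Q_j(e^a+s)\ne a)\to0$. Therefore $\limsup_j\int g_{Q_j}\,d\omega\le(1+\eta)^2\tau_K^*<\tau'$, which contradicts \eqref{eq:dual}.
\end{proof}

\section{Limitations of our reduction}\label{sec:limits}

The proof of Lemma \ref{lem:round} gives no bound on the size of the rounding scheme, so the dependence on $\eps$ in Theorem \ref{thm:main} is not explicit. Theorem \ref{thm:lp} does not use that lemma. Here we show that the two losses in Theorem \ref{thm:merge} are close to the best possible. In particular, preserving the LP optimum up to $1-\eps$ takes polynomially many groups in $1/\eps$, whereas preserving the integral optimum takes exponentially many.

\subsection{The fractional optimum}

\begin{prop}
For every $K\ge2$, some instance satisfies $\E\,\LP_c\le\big(1-\frac1{3\lceil\sqrt K\rceil}\big)\LP$.
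\end{prop}

\begin{proof}
Take a star with unit weights whose $k=\lceil\sqrt K\rceil+1$ leaves are the terminals. Every position $x$ of the center costs $\sum_i(1-x_i)=k-1$. With probability at least $1-e^{-k(k-1)/(2K)}>1/3$, two leaves have the same color, and then $\LP_c\le k-2$.
\end{proof}

\subsection{The integral optimum}

\begin{theorem}\label{thm:tight}
For every $K\ge2$, some instance satisfies $\E\,\OPT_c\le\big(1-\frac1{100\log_2K}\big)\OPT$.
\end{theorem}

\begin{proof}
Let $B=2^b$ satisfy $K/2<B\le K$. The Bene\v{s} network \cite{Ben64} has $B$ input wires, $B$ output wires and $S=(2b-1)B/2$ switches. A switch has incoming wires $u_1,u_2$ and outgoing wires $v_1,v_2$, and it can be set to either of the two matchings between them. Every setting of the switches gives $B$ disjoint paths from the inputs to the outputs. Every bijection between inputs and outputs arises in this way.

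We create one node per wire, and make the inputs and outputs terminals. To each switch we attach $N$ copies of the following gadget. It has two new terminals $p_0,p_1$ and a node $s$ that is joined to each of them by an edge of weight $6$. For all $i,j\in\{1,2\}$, it also has a node $a_{ij}$ with unit edges to $u_i$, $v_j$, $s$ and $p_{(i+j)\bmod2}$.

Given labels on the wires, call a pair $u_i,v_j$ a \emph{mismatch} if its labels differ. For a switch, let $\mu\le2$ be the smaller of the numbers of mismatches in its two settings.

\begin{claim}\label{cl:gadget}
Any labels on the four wires and on $p_0,p_1$ extend to the gadget at cost at most $14+\mu$. If $p_0$ and $p_1$ have distinct labels that appear on none of the four wires, then every extension costs at least $14+\mu$.
\end{claim}

\begin{proof}
The two settings consist of the pairs with $i+j$ odd and of those with $i+j$ even. Suppose that the odd setting attains $\mu$; the other case is symmetric. Give $s$, $a_{11}$ and $a_{22}$ the label of $p_0$, and give each other $a_{ij}$ the label of $u_i$. This costs at most $6+4+(4+\mu)$.

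For the lower bound, suppose first that $s$ has the label of $p_0$. One edge of weight $6$ is cut. At most two neighbors of any $a_{ij}$ share a label, so at least two of its edges are cut. If $i+j$ is odd and $u_i,v_j$ is a mismatch, then all four neighbors have different labels, and at least three edges are cut. The total is at least $14+\mu$. The case where $s$ has the label of $p_1$ is symmetric. If $s$ has neither label, then both edges of weight $6$ are cut, as well as at least one edge at each $a_{ij}$. This costs at least $16\ge14+\mu$.
\end{proof}

Consider any labeling of the instance that gives all terminals distinct labels. At each switch, the lower bound of Claim \ref{cl:gadget} applies to at least $N-4$ gadgets. Put each switch in a setting that attains $\mu$. Each of the resulting $B$ paths joins two distinct terminals, so it contains a mismatch. Hence
\[
\OPT\ge(N-4)(14S+B).
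\]

Now take a random coloring $c$. Let $X$ be the number of colors that occur both on an input and on an output. Then
\[
\E X=K\big(1-(1-1/K)^B\big)^2\ge K(1-e^{-1/2})^2\ge K/7 .
\]
Set the switches so that at least $X$ paths have ends of equal color. Give every wire, other than the outputs, the color of the input of its path. There are at most $B-X$ mismatches on these paths, so Claim \ref{cl:gadget} gives $\OPT_c\le N(14S+B-X)$. Since $14S+B\le14K\log_2K$,
\[
\frac{\E\,\OPT_c}{\OPT}\le\frac N{N-4}\Big(1-\frac1{98\log_2K}\Big).
\]
Taking $N$ large completes the proof.
\end{proof}

\begin{thebibliography}{BHPZ26b}

\bibitem[AFP00]{AFP00}
L.~Ambrosio, N.~Fusco, and D.~Pallara.
\emph{Functions of Bounded Variation and Free Discontinuity Problems}.
Oxford University Press, 2000.

\bibitem[AKT21]{AKT21}
A.~Abboud, R.~Krauthgamer, and O.~Trabelsi.
Subcubic algorithms for Gomory--Hu tree in unweighted graphs.
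In \emph{STOC}, 2021.

\bibitem[AMM17]{AMM17}
H.~Angelidakis, Y.~Makarychev, and P.~Manurangsi.
An improved integrality gap for the C\u{a}linescu--Karloff--Rabani relaxation for multiway cut.
In \emph{IPCO}, pages 39--50, 2017.

\bibitem[BCG17]{BCG17}
A.~Braides, S.~Conti, and A.~Garroni.
Density of polyhedral partitions.
\emph{Calculus of Variations and Partial Differential Equations}, 56, article 28, 2017.

\bibitem[BCKM20]{BCKM20}
K.~B\'erczi, K.~Chandrasekaran, T.~Kir\'aly, and V.~Madan.
Improving the integrality gap for multiway cut.
\emph{Mathematical Programming}, 183, 2020. arXiv:1807.09735.

\bibitem[Ben64]{Ben64}
V.~E.~Bene\v{s}.
Optimal rearrangeable multistage connecting networks.
\emph{Bell System Technical Journal}, 43:1641--1656, 1964.

\bibitem[BHPZ26a]{BHPZ26a}
J.~Brakensiek, N.~Huang, A.~Potechin, and U.~Zwick.
Improved approximation algorithms for multiway cut by large mixtures of new and old rounding schemes.
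arXiv:2603.28700, 2026.

\bibitem[BHPZ26b]{BHPZ26b}
J.~Brakensiek, N.~Huang, A.~Potechin, and U.~Zwick.
Improved lower bounds on the approximability of multiway cut using Sherali--Adams relaxations.
arXiv:2611.05511, 2026.

\bibitem[BNS13]{BNS13}
N.~Buchbinder, J.~Naor, and R.~Schwartz.
Simplex partitioning via exponential clocks and the multiway cut problem.
In \emph{STOC}, pages 535--544, 2013.

\bibitem[CKL+22]{CKLPPS22}
L.~Chen, R.~Kyng, Y.~P.~Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva.
Maximum flow and minimum-cost flow in almost-linear time.
In \emph{FOCS}, 2022.

\bibitem[CKR00]{CKR00}
G.~C\u{a}linescu, H.~Karloff, and Y.~Rabani.
An improved approximation algorithm for multiway cut.
\emph{Journal of Computer and System Sciences}, 60(3):564--574, 2000.

\bibitem[CM16]{CM16}
C.~Chekuri and V.~Madan.
Simple and fast rounding algorithms for directed and node-weighted multiway cut.
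In \emph{SODA}, 2016.

\bibitem[CM26]{ChM26}
D.~Chakarov and Y.~Makarychev.
An integrality-gap lower bound of 1.2325 for minimum multiway cut.
arXiv:2611.06957, 2026.

\bibitem[DB95]{DB95}
T.~G.~Dietterich and G.~Bakiri.
Solving multiclass learning problems via error-correcting output codes.
\emph{Journal of Artificial Intelligence Research}, 2:263--286, 1995.

\bibitem[DJP+94]{DJPSY94}
E.~Dahlhaus, D.~Johnson, C.~Papadimitriou, P.~Seymour, and M.~Yannakakis.
The complexity of multiterminal cuts.
\emph{SIAM Journal on Computing}, 23(4):864--894, 1994.

\bibitem[FK00]{FK00}
A.~Freund and H.~Karloff.
A lower bound of $8/(7+1/(k-1))$ on the integrality ratio of the C\u{a}linescu--Karloff--Rabani relaxation for multiway cut.
\emph{Information Processing Letters}, 75:43--50, 2000.

\bibitem[FW56]{FW56}
M.~Frank and P.~Wolfe.
An algorithm for quadratic programming.
\emph{Naval Research Logistics Quarterly}, 3:95--110, 1956.

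\bibitem[GS99]{GS99}
V.~Guruswami and M.~Sudan.
Improved decoding of Reed--Solomon and algebraic-geometry codes.
\emph{IEEE Transactions on Information Theory}, 45(6):1757--1767, 1999.

\bibitem[KKS+04]{KKSTY04}
D.~Karger, P.~Klein, C.~Stein, M.~Thorup, and N.~Young.
Rounding algorithms for a geometric embedding of minimum multiway cut.
\emph{Mathematics of Operations Research}, 29(3):436--461, 2004.

\bibitem[KLOS14]{KLOS14}
J.~Kelner, Y.~T.~Lee, L.~Orecchia, and A.~Sidford.
An almost-linear-time algorithm for approximate max flow in undirected graphs, and its multicommodity generalizations.
In \emph{SODA}, 2014.

\bibitem[LP20]{LP20}
J.~Li and D.~Panigrahi.
Deterministic min-cut in poly-logarithmic max-flows.
In \emph{FOCS}, 2020.

\bibitem[MNRS08]{MNRS08}
R.~Manokaran, J.~Naor, P.~Raghavendra, and R.~Schwartz.
SDP gaps and UGC hardness for multiway cut, 0-extension, and metric labeling.
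In \emph{STOC}, pages 11--20, 2008.

\bibitem[Ope26]{OAI26}
OpenAI.
The Unique Games Theorem.
Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[Pen16]{Peng16}
R.~Peng.
Approximate undirected maximum flows in $O(m\,\mathrm{polylog}(n))$ time.
In \emph{SODA}, 2016.

\bibitem[RST14]{RST14}
H.~R\"acke, C.~Shah, and H.~T\"aubig.
Computing cut-based hierarchical decompositions in almost linear time.
In \emph{SODA}, 2014.

\bibitem[She13]{She13}
J.~Sherman.
Nearly maximum flows in nearly linear time.
In \emph{FOCS}, 2013.

\bibitem[She17]{She17}
J.~Sherman.
Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow.
In \emph{STOC}, 2017.

\bibitem[SV14]{SV14}
A.~Sharma and J.~Vondr\'ak.
Multiway cut, pairwise realizable distributions, and descending thresholds.
In \emph{STOC}, pages 724--733, 2014.

\end{thebibliography}
\end{document}
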